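\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\def\e{\epsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\H{\mathcal H}
\def\C{\mathcal C}
\def\D{\mathcal D}
\def\sU{\mathsf U}
\def\Dom{\operatorname{Dom}}

\begin{document}

\title{The linearized heat equation for some deterministic anharmonic chains with conservative kicks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an infinite chain of anharmonic oscillators that obeys Newton's equations, except that at prescribed times all the velocities of one of three sublattices are reversed. The potential is analytic and uniformly convex, with bounded and nonconstant second derivative. For every temperature and every mean frequency of the kicks, we show that their times can be fixed once and for all so that the equilibrium fluctuations of stretch and energy converge, in the diffusive scaling, to the solution of a linear stochastic heat equation. The conductivity is finite and strictly positive. Only the initial configuration of the chain is random. The same limit holds conditionally on the kicks, in probability, when they are produced by three Poisson clocks shared by the whole chain.
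\end{abstract}

\section{Introduction}

Deriving the heat equation from the motion of a chain of oscillators is a long-standing problem (see \cite{BLR} and \cite{Olla}). Most of the progress has come from adding to Newton's equations a noise that conserves energy and acts independently at every site. Harmonic chains with such noises are well understood (see \cite{B07}, \cite{FNO}, \cite{KOS18} and \cite{KOS26}). Much less is known for anharmonic chains. For independent random reversals of the velocities, Bernardin and Olla proved in \cite{BO} that the Green--Kubo formula converges. Olla and Sasada obtained in \cite{OS} the linearized heat equation for the equilibrium fluctuations. Their proof uses Varadhan's non-gradient method, and it requires an almost harmonic potential and a noise that also moves the positions. The recent account in \cite{KOS26} reports no further result for anharmonic chains.

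Another line of research tries to do without the noise. We mention the weak coupling limit of Dolgopyat and Liverani \cite{DL} and the coupled maps of Bricmont and Kupiainen \cite{BK}. The work closest to ours is \cite{CLO}, where Canestrari, Liverani and Olla derive the heat equation for the mean energy profile of a harmonic chain. There each particle feels its own chaotic magnetic field, whose speed diverges with the size of the system. In all the models mentioned so far every site has its own source of randomness: a noise, or a hyperbolic degree of freedom with a random initial state. This leaves open whether the anharmonicity of the chain can supply the randomness by itself.

\medskip

We give a positive answer for the system
\begin{equation}\label{chain}
\left\{\begin{array}{ll}
\dot r_x=p_x-p_{x-1},\qquad \dot p_x=V'(r_{x+1})-V'(r_x), & x\in\Z,\quad t\notin\{s_1,s_2,\dots\},\\[6pt]
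p_x(s_n)=-p_x(s_n-), & x\in a_n+3\Z,
\end{array}\right.
\end{equation}
where all the other coordinates are continuous at time $s_n$. Here $0<s_1<s_2<\cdots\to\infty$ and $a_n\in\{0,1,2\}$, and we call $\omega=(s_n,a_n)_{n\geq1}$ a \emph{schedule}. Once $\omega$ is fixed, the evolution is deterministic, invertible and periodic in space. It conserves stretch and energy, has no auxiliary variables, and does not depend on any scaling parameter.

Our main result is that there are schedules, of any prescribed frequency, for which the equilibrium fluctuations of stretch and energy converge in the diffusive scaling to the stationary solution of
\begin{equation}\label{limit}
\partial_tY=\Sigma Q^{-1}\partial_y^2Y+\sqrt{2\Sigma}\;\partial_y\dot{\mathsf W}.
\end{equation}
In this equation $Q$ is the static covariance matrix, $\Sigma$ is a positive definite Green--Kubo matrix and $\dot{\mathsf W}$ is a space-time white noise. This white noise is produced from the initial positions and velocities alone. We first prove the limit conditionally on a schedule drawn from three Poisson clocks, and then select one schedule that works at all scales.

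The nonlinearity is essential to the argument. If $V(r)=r^2/2$, then $\sum_x(p_xp_{x+3m}+r_xr_{x+3m})$ is conserved for every $m$ and every schedule. For anharmonic $V$, the particles of one sublattice oscillate between their frozen neighbors with rationally independent frequencies. We use this to show that stretch and energy are the only conserved quantities, and that everything else is weakly mixing.

We have no spectral gap and no sector condition. In their place we construct an operator $X$ that measures the position of an observable. With its help, the Liouville operator at wave number $k$ becomes a \emph{bounded} perturbation, of size $O(k)$, of the one at wave number zero. The perturbation is odd in the velocities, and the averaged kicks act as a friction on odd observables. These two facts allow a second order expansion in $k$ without a gap. Expansions of fibered generators with a gap are familiar for a single particle (see \cite{KS} and \cite{CDM}). Our weighted estimate is in the spirit of \cite{CT} and of the cutoff estimate in \cite{JLQY}.

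Our results have some limitations. Unlike those of \cite{CLO}, they concern equilibrium fluctuations and linear response. System \eqref{chain} is not autonomous, and the schedule is selected by a probabilistic argument, so it is not explicit. We also need $V''$ to be bounded, which excludes quartic potentials.

\medskip

The paper is organized as follows. Sections \ref{sec2} and \ref{sec3} contain the setting and the statements. In Section \ref{sec4} we construct $X$ and decompose the dynamics according to the wave number. In Section \ref{sec5} we determine the conserved quantities. Section \ref{sec6} deals with the resolvent estimates and the coefficients of \eqref{limit}. The two limit theorems are proved in Section \ref{sec7}.

\section{Notations and assumptions}\label{sec2}

\begin{Hypothesis}\label{H1}
The potential $V:\R\to\R$ is real analytic and each of its derivatives has at most polynomial growth. Moreover, $0<c_-\leq V''\leq c_+$, and $V''$ is not constant.
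\end{Hypothesis}

An example is $V(r)=r^2/2+\theta\sqrt{1+r^2}$, with any $\theta>0$. We fix a temperature $T>0$ and a frequency $\gamma>0$. The letter $c$ denotes constants that may depend on $V$, $T$ and $\gamma$.

Let $e_x=p_x^2/2+V(r_x)$, and let $\mu$ be the product probability measure on configurations $\eta=(r_x,p_x)_{x\in\Z}$ with one-site density proportional to $\exp(-e_x/T)$. Gibbs states with nonzero tension are included, since adding a linear term to $V$ changes neither \eqref{chain} nor Hypothesis \ref{H1}. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and the norm of complex $L^2(\mu)$, and $L^2_0$ for the centered functions. The shifts $\tau_x$ satisfy $\tau_xp_0=p_x$, and $E_\Lambda$ is the conditional expectation given the sites in $\Lambda$. The space $\C$ consists of the smooth functions of finitely many coordinates which, together with each of their derivatives, have polynomial growth. We set $\C_0=\C\cap L^2_0$.

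The differential equations in \eqref{chain} are globally Lipschitz in the norm $(\sum_xe^{-|x|}|\eta_x|^2)^{1/2}$, and their flow preserves $\mu$ (see \cite{LLL}). Composition with the flow defines a unitary group $U_t=e^{tA}$ on $L^2(\mu)$. On $\C\subset\Dom A$ we have
\[
A=\sum_xA_x,\qquad A_x=p_x(\partial_{r_x}-\partial_{r_{x+1}})+\big(V'(r_{x+1})-V'(r_x)\big)\partial_{p_x}.
\]
Each $A_x$ is antisymmetric, and a direct computation gives
\begin{equation}\label{bracket}
A_xA_{x+1}-A_{x+1}A_x=V''(r_{x+1})R_x,\qquad R_x:=p_x\partial_{p_{x+1}}-p_{x+1}\partial_{p_x}.
\end{equation}
The conserved densities and their currents are
\[
w_x=\big(r_x-\mu(r_0),\,e_x-\mu(e_0)\big),\qquad j_x=(j_x^1,j_x^2)=\big(-p_x,\,-p_xV'(r_{x+1})\big),
\]
so that $Aw_x=j_{x-1}-j_x$. The covariance matrix of $w_0$ is denoted by $Q$.

Let $\Theta_a$ be the composition with the reversal of all $p_x$, $x\in a+3\Z$. We put
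\[
\nabla_a=\Theta_a-I,\qquad \Theta=\Theta_0\Theta_1\Theta_2,\qquad \Pi=\prod_a\frac{I+\Theta_a}2,\qquad S=\gamma\sum_a\nabla_a .
\]
The even and odd parts of $f$ are $f^\pm=(f\pm\Theta f)/2$. We have $\Theta U_t\Theta=U_{-t}$, and
\begin{equation}\label{friction}
\D(f):=-\langle Sf,f\rangle=\frac\gamma2\sum_a\|\nabla_af\|^2\geq2\gamma\|f-\Pi f\|^2\geq2\gamma\|f^-\|^2 .
\end{equation}
Under \eqref{chain}, observables evolve by the unitary operators
\begin{equation}\label{koopman}
U^\omega_t=U_{s_1}\Theta_{a_1}U_{s_2-s_1}\cdots\Theta_{a_n}U_{t-s_n},\qquad s_n\leq t<s_{n+1}.
\end{equation}
Let $N_a(t)$ be the number of kicks of type $a$ up to time $t$, and let $L=A+S$. For every schedule and every $G\in C^1([0,t];\Dom A)$,
\begin{equation}\label{ito}
U^\omega_tG_t-G_0=\int_0^tU^\omega_s(\partial_s+L)G_s\,ds+\sum_a\int_0^tU^\omega_{s-}\nabla_aG_s\,\big(dN_a(s)-\gamma\,ds\big).
\end{equation}
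We denote by $\P$ the law on schedules under which $N_0,N_1,N_2$ are independent Poisson processes of rate $\gamma$, and by $\E$ its expectation. Then $\E\,U^\omega_t=e^{tL}$, and the last term in \eqref{ito} is a martingale.

Finally, for $\phi\in H^1=H^1(\R;\R^2)$ and $\e\in(0,1]$ we define the fluctuation fields
\[
Y_\e(\phi)=\sqrt\e\sum_{x\in\Z}\phi(\e x)\cdot w_x,\qquad Y^{\e,\omega}_t(\phi)=U^\omega_{t/\e^2}Y_\e(\phi).
\]
They satisfy
\begin{equation}\label{static}
\|Y^{\e,\omega}_t(\phi)\|=\|Y_\e(\phi)\|\leq c\,\|\phi\|_{H^1}.
\end{equation}

\section{Main results}\label{sec3}

Hypothesis \ref{H1} is assumed throughout. The first result provides the conductivity.

\begin{Theorem}\label{thm-kappa}
The limit
\begin{equation}\label{GK}
\kappa=\lim_{\lambda\downarrow0}\frac1{T^2}\int_0^\infty e^{-\lambda t}\sum_{x\in\Z}\langle e^{tL}j^2_x,j^2_0\rangle\,dt
\end{equation}
exists. Moreover, $c_0\,\gamma(1+\gamma)^{-2}\leq\kappa\leq c_+/(2\gamma)$ for some $c_0=c_0(V,T)>0$.
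\end{Theorem}

We set
\[
\Sigma=\begin{pmatrix}T/(2\gamma)&0\\0&T^2\kappa\end{pmatrix},\qquad D=Q^{-1}\Sigma,\qquad \mathcal P_t=\exp(tD\partial_y^2).
\]
The stationary solution of \eqref{limit} is the centered Gaussian process $Y_t(\phi)$ with
\begin{equation}\label{cov}
\operatorname{Cov}\big(Y_t(\phi),Y_s(\psi)\big)=\int_\R\psi\cdot Q\,\mathcal P_{t-s}\phi\,dy,\qquad s\leq t.
\end{equation}
The second component of $T^2Q^{-1}Y$ is the fluctuation of the temperature, so the second row of \eqref{limit} is Fourier's law with conductivity $\kappa$.

A \emph{datum} is a list $\mathbf d=(t_1,\phi_1;\dots;t_n,\phi_n)$, with $0\leq t_1<\dots<t_n$ and $\phi_l\in H^1$. We define
\[
F^\omega_\e(\mathbf d)=\int\exp\Big(i\sum_lY^{\e,\omega}_{t_l}(\phi_l)\Big)\,d\mu ,
\]
and we denote by $F(\mathbf d)$ the corresponding characteristic function of $Y$. The schedule is not averaged in $F^\omega_\e$.

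\begin{Theorem}\label{thm-quenched}
For every datum $\mathbf d$ we have $\lim_{\e\to0}\E\,|F^\omega_\e(\mathbf d)-F(\mathbf d)|=0$.
\end{Theorem}

The next statement is the main one, and it involves no noise.

\begin{Theorem}\label{thm-det}
There exists a schedule $\omega$, depending only on $V$, $T$ and $\gamma$, with the following properties.
\begin{enumerate}
\item For $a=0,1,2$ we have $N_a(t)/t\to\gamma$, as $t\to\infty$.
\item As $\e\to0$, the finite-dimensional distributions of $\{Y^{\e,\omega}_t(\phi):t\geq0,\ \phi\in H^1\}$ under $\mu$ converge to those of $Y$, and the covariances converge to \eqref{cov}.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Let $\psi\in C_c^\infty(\R;\R^2)$ and let $\mu_\e\propto e^{Y_\e(\psi)}\mu$. This is a local Gibbs state whose temperature and tension vary by $O(\sqrt\e)$. The exponential moments of $Y_\e(\psi)$ stay bounded as $\e\to0$, so Theorem \ref{thm-det} gives $\int Y^{\e,\omega}_t(\phi)\,d\mu_\e\to\int\psi\cdot Q\mathcal P_t\phi\,dy$. In other words, the mean profile solves $\partial_tu=\Sigma Q^{-1}\partial_y^2u$, with $u(0)=Q\psi$.
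\end{Remark}

\section{The Bloch decomposition of system \eqref{chain}}\label{sec4}

\subsection{A position operator for observables}

Let $\mathcal N_x$ be the nonnegative self-adjoint operator with form $\|\partial_{r_x}f\|^2+\|\partial_{p_x}f\|^2$. Since $\mu$ is a product measure, these operators commute with each other, with every $E_\Lambda$ and with every $\Theta_a$. The one-site measure is uniformly log-concave, so the Poincar\'e inequality gives $\mathcal N_x\geq c\,(I-E_{\Z\setminus\{x\}})$, with $c>0$. Hence the form sum $\sum_xe^{2x}\mathcal N_x$ is injective on $L^2_0$, and there we can define
\[
X=\frac12\log\Big(\sum_{x\in\Z}e^{2x}\mathcal N_x\Big).
\]
This operator commutes with $E_\Lambda$, with $\Theta_a$ and with complex conjugation, and
\begin{equation}\label{covariant}
\tau_xX\tau_{-x}=X-x.
\end{equation}
Let $\mathcal V=\Dom e^X\cap\Dom e^{-X}$, with the norm $\|f\|_{\mathcal V}=\|e^Xf\|+\|e^{-X}f\|$. If $\Lambda$ is finite, then $X$ is bounded below on $E_\Lambda L^2_0$, and there $\|\cdot\|_{\mathcal V}$ is equivalent to the first Sobolev norm. Since $E_{[-n,n]}f\to f$ in $\mathcal V$ for all $f\in\mathcal V$, it follows that $\C_0$ is a dense subspace of $\mathcal V$.

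\begin{Lemma}\label{lem-weight}
For $t\in\R$ and $s\in[-1,1]$ we have $\|e^{sX}U_te^{-sX}\|\leq e^{c|t|}$.
\end{Lemma}

\begin{proof}
The difference $\delta$ of two solutions of Newton's equations satisfies $|\dot\delta_x|\leq c(|\delta_{x-1}|+|\delta_x|+|\delta_{x+1}|)$. If $\delta(0)$ has finite support, iteration of this inequality gives
\[
\sum_xe^{-2x}|\delta_x(t)|^2\leq e^{2c|t|}\sum_xe^{-2x}|\delta_x(0)|^2 .
\]
Let $f\in\C_0$ have bounded derivatives. The chain rule, applied in any finite set of coordinates, yields
\[
\sum_xe^{2x}|\partial_{\eta_x}U_tf|^2\leq e^{2c|t|}\,U_t\Big(\sum_xe^{2x}|\partial_{\eta_x}f|^2\Big),\qquad\mu\text{-a.e.}
\]
By integration, $\|e^XU_tf\|\leq e^{c|t|}\|e^Xf\|$. Such functions form a core for $e^X$, so the case $s=1$ is proved. The case $s=-1$ follows by taking adjoints, and the other cases follow from the three lines theorem.
\end{proof}

\subsection{The dynamics at a given wave number}

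Let $P=\mathbf 1_{[0,3)}(X)$ and $\H=PL^2_0$. We give $\H$ the inner product $(h,h')=\frac13\langle h,h'\rangle$, with norm $|h|$. The operators $\Theta_a$ and $S$ act on $\H$. For $h\in\H$ we write $\D(h)=-(Sh,h)$, so that \eqref{friction} holds in $\H$ with the norm $|\cdot|$.

By \eqref{covariant}, the map $f\mapsto(P\tau_xf)_{x\in3\Z}$ identifies $L^2_0$ with $\ell^2(3\Z;PL^2_0)$, and $\|P\tau_xf\|\leq ce^{-|x|}\|f\|_{\mathcal V}$. For $f\in\mathcal V$ we define the Bloch transform
\[
\hat f(k)=\sum_{x\in3\Z}P\tau_xe^{-ikX}f=e^{-ikX}\sum_{x\in3\Z}e^{ikx}P\tau_xf,\qquad |k|\leq\pi/3 .
\]
It is a smooth $\H$-valued function, $\widehat{\Theta_af}=\Theta_a\hat f$, and $\widehat{\tau_xf}(k)=e^{-ikx}\hat f(k)$ for $x\in3\Z$. By Parseval's identity the transform extends to an isomorphism of $L^2_0$ onto $L^2(-\pi/3,\pi/3;\H)$, with
\begin{equation}\label{parseval}
\|f\|^2=\frac9{2\pi}\int_{-\pi/3}^{\pi/3}|\hat f(k)|^2\,dk .
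\end{equation}
We write $[f]=\hat f(0)$, with the convention $[1]=0$. Then
\begin{equation}\label{extensive}
([f],[g])=\frac13\sum_{x\in3\Z}\langle\tau_xf,g\rangle,\qquad f,g\in\mathcal V .
\end{equation}
The map $f\mapsto[f]$ is bounded from $\mathcal V$ to $\H$ and is the identity on $\H\subset\mathcal V$. Therefore $[\C_0]$ is dense in $\H$. Thus $\H$ is a realization of the usual Hilbert space of extensive observables (see \cite{Spohn}).

\begin{Proposition}\label{prop-fiber}
There are skew-adjoint operators $A(k)$ on $\H$ such that $\widehat{U_tf}(k)=e^{tA(k)}\hat f(k)$ for $f\in\mathcal V$. They anticommute with $\Theta$, and $A(k)\hat f(k)=\widehat{Af}(k)$ for $f\in\C_0$. For $|k|\leq1/4$ they all have the same domain, and there is a bounded operator $B$ such that
\begin{equation}\label{expansion}
\|A(k)-A(0)-kB\|\leq c\,k^2 .
\end{equation}
\end{Proposition}

\begin{proof}
Let $k\in\mathbb C$, with $|\operatorname{Im}k|<1$. By Lemma \ref{lem-weight} and \eqref{covariant}, the operator $e^{-ikX}U_te^{ikX}$ has norm at most $e^{c|t|}$ and commutes with $\tau_3$. On $\ell^2(3\Z;\H)$ it is the convolution with the kernel $e^{ikx}e^{-ikX}(P\tau_xU_tP)e^{ikX}$. Lemma \ref{lem-weight} also gives $\|P\tau_xU_tP\|\leq ce^{c|t|-|x|}$. Hence the sum of the kernel,
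\[
\sU_t(k)=\sum_{x\in3\Z}e^{ikx}e^{-ikX}(P\tau_xU_tP)e^{ikX},
\]
is an operator on $\H$ that is analytic in $k$ and strongly continuous in $t$. The norm of a convolution with summable kernel is the maximum of the norm of its symbol. Therefore
\begin{equation}\label{strip}
\|\sU_t(k)\|\leq e^{c|t|},
\end{equation}
and $\|\sU_t(k)\|\leq1$ if $k$ is real. Summing the kernel is multiplicative. So, for real $k$, the operators $\sU_t(k)$ form a unitary group $e^{tA(k)}$, and $\widehat{U_tf}(k)=\sU_t(k)\hat f(k)$. The identities $\Theta U_t\Theta=U_{-t}$ and $U_tf-f=\int_0^tU_sAf\,ds$, together with continuity in $k$, give the second sentence of the statement.

For $0<t\leq1$, let $\Gamma_t(k)=t^{-1}(\sU_{-t}(0)\sU_t(k)-I)$. If $|h|=1$, the function $k\mapsto(\Gamma_t(k)h,h)$ is analytic in the unit disk and vanishes at zero. By \eqref{strip}, its real part is at most $t^{-1}(e^{ct}-1)\leq e^c$. The Borel--Carath\'eodory inequality bounds its modulus by $2e^c$ for $|k|\leq1/2$. The norm of an operator is at most twice its numerical radius, so $\|\Gamma_t(k)\|\leq4e^c$ there. Cauchy's estimates now give, uniformly in $t$,
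\begin{equation}\label{cauchy}
\|\Gamma_t'(0)\|\leq c,\qquad\|\Gamma_t(k)-k\Gamma_t'(0)\|\leq c|k|^2,\qquad|k|\leq1/4 .
\end{equation}
Let $k$ be real. A vector $h$ belongs to $\Dom A(k)$ if and only if $|\sU_t(k)h-h|=O(t)$. Since $\|\sU_t(k)-\sU_t(0)\|\leq ct$, the domains coincide, and on them $\Gamma_t(k)h\to(A(k)-A(0))h$ as $t\to0$. Then \eqref{expansion} follows from \eqref{cauchy}, with $B$ any weak limit point of $\Gamma_t'(0)$.
\end{proof}

We put $L(k)=A(k)+S$ and $\sU_t=\sU_t(0)$, and we define $\sU^\omega_t$ by \eqref{koopman} with $\sU$ in place of $U$. The operators $\sU^\omega_t$ preserve real functions. By averaging \eqref{koopman} and taking the Laplace transform, we see that the Bloch transform turns $(\lambda-L)^{-1}$ into $(\lambda-L(k))^{-1}$.

For $b\in\mathbb C^2$, let
\[
W_b(k)=\sum_{a=0}^2e^{ika}\,b\cdot\hat w_a(k),\qquad J_b(k)=\sum_{a=0}^2e^{ika}\,b\cdot\hat j_a(k),
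\]
and let $W_b$ and $J_b$ be their values at $k=0$. The vector $J_b(k)$ is odd, and
\begin{equation}\label{continuity}
\nabla_aW_b(k)=0,\qquad A(k)W_b(k)=(e^{ik}-1)J_b(k),\qquad(W_b,W_{b'})=\bar b'\cdot Qb .
\end{equation}
In particular, every element of $\mathcal E=\{W_b:b\in\mathbb C^2\}$ is fixed by $\sU_t$ and $\Theta_a$.

\subsection{Wave packets}

Let $\mathcal S_0$ be the space of real Schwartz functions whose Fourier transform $\tilde\psi(\xi)=\int e^{-i\xi y}\psi(y)\,dy$ has compact support. Let $\psi\in\mathcal S_0$, $\phi\in\mathcal S_0^2$ and $f\in\C_0$. For small $\e$, Poisson's summation formula shows that the Bloch transforms of $\sqrt\e\sum_{x\in3\Z}\psi(\e x)\tau_xf$ and of $Y_\e(\phi)$ are, respectively,
\begin{equation}\label{poisson}
\frac1{3\sqrt\e}\,\tilde\psi(k/\e)\hat f(k)\qquad\text{and}\qquad\frac1{3\sqrt\e}\,W_{\tilde\phi(k/\e)}(k).
\end{equation}
Let $\mathcal W\subset L^2(\R;\H)$ be the space of finite sums $\Phi=\sum_l\psi_lh_l$, with $\psi_l\in\mathcal S_0$ and real $h_l\in\H$. For small $\e$, let $Z_\e\Phi$ be the real element of $L^2_0$ with Bloch transform $(3\sqrt\e)^{-1}\tilde\Phi(k/\e)$. By \eqref{parseval}, we have $\|Z_\e\Phi\|=\|\Phi\|_{L^2(\R;\H)}$.

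\begin{Lemma}\label{lem-gauss}
As $\e\to0$, the variables $Z_\e\Phi$, $\Phi\in\mathcal W$, converge jointly in law under $\mu$ to a centered Gaussian family, whose covariance is the inner product of $L^2(\R;\H)$. For fixed $\Phi$, the squares $(Z_\e\Phi)^2$ are uniformly integrable as $\e\to0$. For fixed $t$ and $\omega$, we have $\|U^\omega_tZ_\e\Phi-Z_\e\sU^\omega_t\Phi\|\to0$.
\end{Lemma}

\begin{proof}
If $f\in\C_0$ is real, then by \eqref{poisson} the variable $Z_\e(\psi[f])$ differs from $\sqrt\e\sum_{x\in3\Z}\psi(\e x)\tau_xf$ by $o(1)$ in $L^2(\mu)$. The central limit theorem for finitely dependent variables applies to linear combinations of such sums. The first claim follows because $Z_\e$ is isometric and $[\C_0]$ is dense. The second holds because the second moments converge as well. The third follows from the norm continuity of $k\mapsto\sU_t(k)$.
\end{proof}

\section{The conserved quantities}\label{sec5}

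This is the only section in which we use that $V$ is analytic and not harmonic. The last step of the next proof is an $L^2$ counterpart of the exchangeability argument of \cite{FFL}.

\begin{Proposition}\label{prop-erg}
Every finite-dimensional subspace of $\H$ that is invariant under all $\sU_t$ and all $\Theta_a$ is contained in $\mathcal E$.
\end{Proposition}

\begin{proof}
Let $\mathcal F$ be such a subspace. If $\Lambda$ is a finite interval and $f\in\C_0$ depends only on the sites in $\Lambda$, then \eqref{extensive} gives $|[f]|^2\leq|\Lambda|\,\|f\|^2$. So each $h\in\H$ determines functions $h_\Lambda\in E_\Lambda L^2_0$ with $(h,[f])=\langle h_\Lambda,f\rangle$ for all such $f$. They satisfy
\begin{equation}\label{marginals}
\|h_\Lambda\|^2\leq|\Lambda|\,|h|^2,\qquad h_{\Lambda+3}=\tau_3h_\Lambda,\qquad E_\Lambda h_{\Lambda'}=h_\Lambda\quad\text{if }\Lambda\subset\Lambda'.
\end{equation}

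{\em Step 1. The frequencies.} The flow of $A_x$ acts on $(r_x,r_{x+1},p_x)$ and preserves $\mu$ and $\ell=r_x+r_{x+1}$. It is the motion of one particle in the uniformly convex well $V(r)+V(\ell-r)$. Outside the line $\{(s,s,0):s\in\R\}$ all its orbits are periodic. By the implicit function theorem, their angular frequency $\nu_x$ is real analytic on the complement of this line, which is connected. As the point approaches $(s,s,0)$, the frequency tends to $\sqrt{2V''(s)}$. Thus $\nu_x$ is not constant, its level sets are null, and its law under $\mu$ has no atoms. For fixed $a$, the variables $\nu_x$, $x\in a+3\Z$, are independent.

{\em Step 2. From a sublattice to a single particle.} We claim that
\begin{equation}\label{single}
(h,[A_xf])=0,\qquad h\in\mathcal F,\quad x\in\Z,\quad f\in\C .
\end{equation}
Fix $a$. On $\C$ we have $A^a:=\sum_{x\in a+3\Z}A_x=\frac12(A-\Theta_aA\Theta_a)$. The operator $\frac12(A(0)-\Theta_aA(0)\Theta_a)$ maps $\mathcal F$ to itself and is skew-Hermitian there. Hence, to prove \eqref{single} for $x\in a+3\Z$, we may assume that $h$ is an eigenvector, with eigenvalue $i\alpha$.

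Let $\Lambda$ be an interval made of blocks $\{x,x+1,x+2\}$, $x\in a+3\Z$. Then $A^ah_\Lambda=i\alpha h_\Lambda$ in the sense of distributions on $\R^{2\Lambda}$. The vector field $A^a$ is smooth and complete on this space, so $h_\Lambda$ is an eigenfunction of its flow. The commuting vector fields $\nu_x^{-1}A_x$, $x\in\Lambda\cap(a+3\Z)$, generate a measure preserving action of a torus. Let $h_\Lambda=\sum_nh_n$ be the corresponding Fourier decomposition. The flow of $A^a$ multiplies $h_n$ by $\exp(it\sum_xn_x\nu_x)$. Therefore $h_n$ vanishes outside the set $\{\sum_xn_x\nu_x=\alpha\}$, which by Step 1 is null if $n\neq0$. It follows that $h_\Lambda$ is invariant under the flow of each of these $A_x$. Since $\Lambda$ can be taken arbitrarily large, \eqref{single} is proved.

{\em Step 3. Conclusion.} Let $h\in\mathcal F$. We apply \eqref{bracket} to the function $f/V''(r_{x+1})\in\C$, and from \eqref{single} we get $(h,[R_xf])=0$. Hence, for every interval $\Lambda$ that contains $x$ and $x+1$,
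\begin{equation}\label{distr}
A_xh_\Lambda=0,\qquad R_xh_\Lambda=0,
\end{equation}
in the sense of distributions. The fields $R_x$ generate all rotations of $(p_x)_{x\in\Lambda}$. So $h_\Lambda$ depends on the velocities only through $\sum_{x\in\Lambda}p_x^2$, and in particular it is symmetric in them.

Write the orthogonal Hoeffding decomposition $h_\Lambda=\sum_{I,K\subset\Lambda}h_{I,K}$. Here $h_{I,K}$ depends on $(r_x)_{x\in I}$ and $(p_x)_{x\in K}$, and is centered in each of these variables. By \eqref{marginals}, it does not depend on $\Lambda$. Its norm does not change if $I$ is shifted by a multiple of $3$, or if $K$ is replaced by a set of the same size. If $K\neq\emptyset$ and $|I|+|K|\geq2$, a long interval therefore carries at least a constant times $|\Lambda|^2$ components with the same norm. By the first bound in \eqref{marginals}, these components vanish. Consequently,
\[
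h_\Lambda=\sum_{x\in\Lambda}\rho(p_x)+G_\Lambda(r).
\]
The second identity in \eqref{distr} reads $p\,\rho'(\bar p)=\bar p\,\rho'(p)$, so $\rho$ is a multiple of $p^2-T$.

The functions associated with $W_b$ are $\frac13\sum_{x\in\Lambda}b\cdot w_x$, and they satisfy \eqref{distr}. After subtracting an element of $\mathcal E$ from $h$, we may thus assume $\rho=0$. The first identity in \eqref{distr} then says that $G_\Lambda$ is a function of $\sum_{x\in\Lambda}r_x$. It is symmetric, so the same counting argument gives $G_\Lambda=\sum_x\rho_1(r_x)$. By \eqref{distr} again, $\rho_1'$ is constant. After subtracting another element of $\mathcal E$, all the $h_\Lambda$ vanish. Then $h=0$, because $[\C_0]$ is dense.
\end{proof}

\begin{Corollary}\label{cor-mixing}
The range of $L(0)$ is dense in $\mathcal E^\perp$. Moreover, for $h,h'\in\mathcal E^\perp$,
\begin{equation}\label{mixing}
\lim_{n\to\infty}\frac1n\sum_{m=0}^{n-1}\E\,|(\sU^\omega_mh,h')|^2=0 .
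\end{equation}
\end{Corollary}

\begin{proof}
If $L(0)^*h=0$, then $\D(h)=0$. Hence $\Theta_ah=h$ and $A(0)h=0$, so that $h\in\mathcal E$ by Proposition \ref{prop-erg}. Thus $\ker L(0)^*=\mathcal E$, which is the first claim.

The map $R\mapsto\E[\sU^\omega_1R(\sU^\omega_1)^*]$ is a contraction on the Hilbert--Schmidt operators of $\mathcal E^\perp$, and its $m$-th power is $R\mapsto\E[\sU^\omega_mR(\sU^\omega_m)^*]$. By the mean ergodic theorem, the Ces\`aro averages of its iterates on $(\cdot,h)h$ converge to a fixed point $R\geq0$. The limit in \eqref{mixing} is $(Rh',h')$.

The random operator $\sU^\omega_1R(\sU^\omega_1)^*$ has the same Hilbert--Schmidt norm as its mean $R$. It is therefore equal to $R$ almost surely. By considering schedules with no kick or one kick in $[0,1]$, and by strong continuity, we find that $R$ commutes with $\sU_1$ and with $\sU_s\Theta_a\sU_{1-s}$, for $0\leq s\leq1$. So it commutes with $\sU_s\Theta_a\sU_{-s}$, hence with $\Theta_a$ and with $\sU_s\Theta\sU_{-s}\Theta=\sU_{2s}$. Its eigenspaces with positive eigenvalue are then finite-dimensional invariant subspaces of $\mathcal E^\perp$. By Proposition \ref{prop-erg}, $R=0$.
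\end{proof}

\section{Energy estimates and the limiting equation}\label{sec6}

Let $|g|_\e^2=|g|^2+\e^{-2}\D(g)$. Suppose that $(\e^2-L(k))g=f+f'$, with $f'$ odd. Then $\e^2|g|_\e^2\leq|f||g|+|f'||g^-|$, and \eqref{friction} gives
\begin{equation}\label{energy}
|g|_\e\leq\e^{-2}|f|+(2\gamma)^{-1/2}\e^{-1}|f'| .
\end{equation}
The same estimate holds for $L$ in $L^2(\mu)$.

\subsection{Proof of Theorem \ref{thm-kappa}}

Let $u_{\lambda,b}=(\lambda-L(0))^{-1}J_b$. The next lemma gives the condition of Kipnis and Varadhan \cite{KV}. Its proof is the parity argument of \cite{BLLO} and \cite{BO}.

\begin{Lemma}\label{lem-KV}
As $\lambda\downarrow0$, we have $\lambda|u_{\lambda,b}|^2\to0$, and $(-S)^{1/2}u_{\lambda,b}$ converges strongly to some $z_b$. Moreover, $(J_b,u_{\lambda,b})\to|z_b|^2\leq|J_b|^2/(2\gamma)$.
\end{Lemma}

\begin{proof}
We omit $b$ and set $z_\lambda=(-S)^{1/2}u_\lambda$. By \eqref{energy}, $\lambda|u_\lambda|^2+|z_\lambda|^2\leq|J|^2/(2\gamma)$, and by \eqref{friction} the vectors $u^-_\lambda$ are bounded. The odd and even parts of the resolvent equation are
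\[
(\lambda-S)u^-_\lambda-A(0)u^+_\lambda=J,\qquad(\lambda-S)u^+_\lambda=A(0)u^-_\lambda .
\]
Since $J$ is odd, we can write $J=(-S)^{1/2}J_*$. We take the product of the first equation with $u^-_{\lambda'}$ and use the second one at $\lambda'$. This gives
\begin{equation}\label{two}
(J,u_{\lambda'})=(J_*,z_{\lambda'})=(z_\lambda,z_{\lambda'})+\lambda(u^-_\lambda,u^-_{\lambda'})+\lambda'(u^+_\lambda,u^+_{\lambda'}).
\end{equation}
Let $z$ and $z'$ be any two weak limit points of $z_\lambda$, possibly equal. If we let first $\lambda'\to0$ and then $\lambda\to0$ along the corresponding sequences, we get $(J_*,z')=(z,z')$. Hence $(z,z')=|z'|^2$ and, by symmetry, $(z',z)=|z|^2$. So $z=z'$. Now \eqref{two} with $\lambda'=\lambda$ gives $\lambda|u_\lambda|^2+|z_\lambda|^2\to(J_*,z)=|z|^2$. Since $z_\lambda\to z$ weakly, all the claims follow.
\end{proof}

By the lemma and \eqref{friction}, the strong limits
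\begin{equation}\label{corrector}
u^-_b=\lim_{\lambda\downarrow0}u^-_{\lambda,b},\qquad b\cdot\chi_a=\lim_{\lambda\downarrow0}\nabla_au_{\lambda,b}
\end{equation}
exist. The two components of $\chi_a$ are real. They lie in $\mathcal E^\perp$, because $\Theta_a\chi_a=-\chi_a$.

Let $J^1,J^2$ and $u^1_\lambda,u^2_\lambda$ correspond to $b=(1,0)$ and $b=(0,1)$. The semigroup $e^{tL}=\E\,U^\omega_t$ preserves $\mathcal V$ and commutes with all shifts. By \eqref{extensive}, the sum in \eqref{GK} converges and equals $(e^{tL(0)}J^2,J^2)$. So $\kappa$ exists and $T^2\kappa=\lim_\lambda\D(u^2_\lambda)$. Since $|J^2|^2=T\mu(V'(r_0)^2)=T^2\mu(V''(r_0))$, the upper bound follows.

For the lower bound, let
\[
f_x=\frac{p_xp_{x+1}}{V''(r_{x+1})},\qquad g_x=A_{x+1}f_x-A_xf_x,\qquad g=[g_0+g_1+g_2].
\]
The function $A_{x+1}f_x$ depends on $r_{x+1},r_{x+2},p_x,p_{x+1}$, and it is odd in $p_x$ and even in $p_{x+1}$. The function $A_xf_x$ depends on $r_x,r_{x+1},p_x,p_{x+1}$, and it has the opposite parities. Therefore $Sg=-2\gamma g$ and, by \eqref{bracket},
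\[
\Pi Ag_x=A_xA_{x+1}f_x-A_{x+1}A_xf_x=p_x^2-p_{x+1}^2 .
\]
Thus $\Pi A(0)g=[p_0^2-p_3^2]=0$. Moreover, $A_1j^2_0=-p_0p_1V''(r_1)$ and $A_0j^2_1=0$, so that by parity
\[
(J^2,g)=\sum_x\langle j^2_x,g_0\rangle=-\langle A_1j^2_0,f_0\rangle+\langle A_0j^2_1,f_0\rangle=T^2 .
\]
We test the resolvent equation with $g$ and obtain
\[
T^2=\lambda(u^2_\lambda,g)+\big(u^2_\lambda-\Pi u^2_\lambda,\;A(0)g+2\gamma g\big).
\]
As $\lambda\to0$, Lemma \ref{lem-KV} and \eqref{friction} give $T^4\leq(2\gamma)^{-1}T^2\kappa\,|A(0)g+2\gamma g|^2$. Since $g$ does not depend on $\gamma$, the theorem is proved.\qed

\medskip

We also have $A(0)J^1=0$, $SJ^1=-2\gamma J^1$, $|J^1|^2=T$ and $(J^1,J^2)=T\mu(V'(r_0))=0$. So $J^1$ is an eigenvector of both $L(0)$ and $L(0)^*$, and
\begin{equation}\label{onsager}
(u^-_b,J_{b'})=\bar b'\cdot\Sigma b,\qquad\frac\gamma2\sum_a|b\cdot\chi_a|^2=|z_b|^2=\bar b\cdot\Sigma b .
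\end{equation}

\subsection{The corrected fluctuation field}

For $\phi\in\mathcal S_0^2$ we define the real function
\[
G_\e(\phi)=(I-\e^{-2}L)^{-1}Y_\e(\phi-D\phi'').
\]

\begin{Proposition}\label{prop-corrected}
As $\e\to0$, the functions
\[
G_\e(\phi)-Y_\e(\phi),\qquad\e^{-2}LG_\e(\phi)-Y_\e(D\phi''),\qquad\e^{-1}\nabla_aG_\e(\phi)-Z_\e(\phi'\cdot\chi_a)
\]
tend to zero in $L^2(\mu)$. Their norms are at most $c\,\|\phi\|_{H^2}$ as soon as $\e\operatorname{supp}\tilde\phi\subset[-1/4,1/4]$.
\end{Proposition}

\begin{proof}
Fix $\xi\in\R$ and $b\in\mathbb C^2$. Let $k=\e\xi$, $u=u_{\e^2,b}$, $B(k)=A(k)-A(0)$ and $\mathcal R_\e=\e^2(\e^2-L(k))^{-1}$. By \eqref{energy},
\begin{equation}\label{contraction}
|\mathcal R_\e f|_\e\leq|f| .
\end{equation}
It follows from \eqref{continuity} and the equation for $u$ that
\[
(\e^2-L(k))\big(W_b(k)+iku\big)=\e^2W_b(k)-ikB(k)u^--\Big\{(e^{ik}-1)J_b(k)-ikJ_b+ikB(k)u^+\Big\}.
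\]
The expression in braces is odd, because $B(k)$ anticommutes with $\Theta$. By \eqref{expansion}, its norm is $O(\e^2+\e^2|u|)$, and this is $o(\e)$ by Lemma \ref{lem-KV}. By \eqref{expansion} and \eqref{corrector}, we have $-ikB(k)u^-=\e^2\xi^2m_b+o(\e^2)$, where $m_b=-iBu^-_b$. Hence \eqref{energy} gives
\[
\big|W_b(k)+iku-\mathcal R_\e(W_b(k)+\xi^2m_b)\big|_\e\to0 .
\]
Next, if $v\in\Dom A(0)$, then
\[
\mathcal R_\e L(0)v=\e^2(\mathcal R_\e v-v)-\mathcal R_\e B(k)v,
\]
and the norm $|\cdot|_\e$ of the right-hand side is $O(\e)$. By Corollary \ref{cor-mixing} and \eqref{contraction}, we conclude that $|\mathcal R_\e m|_\e\to0$ for every $m\in\mathcal E^\perp$. Define a matrix $D'$ by letting $W_{D'b}$ be the orthogonal projection of $m_b$ on $\mathcal E$. We have shown that
\begin{equation}\label{fiberlimit}
g_\e:=\mathcal R_\e W_{b+\xi^2D'b}(k)\qquad\text{satisfies}\qquad|g_\e-W_b(k)-iku|_\e\to0 .
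\end{equation}
In particular, $g_\e\to W_b$, $\e^{-1}g_\e^-\to i\xi u^-_b$ and $\e^{-1}\nabla_ag_\e\to i\xi\,b\cdot\chi_a$.

To identify $D'$, we test the equation for $g_\e$ with $W_{b'}(k)$. By \eqref{continuity},
\[
(g_\e,W_{b'}(k))+\e^{-2}\big(g^-_\e,(e^{ik}-1)J_{b'}(k)\big)=(W_{b+\xi^2D'b}(k),W_{b'}(k)).
\]
In the limit, \eqref{onsager} gives $\xi^2\,\bar b'\cdot\Sigma b=\xi^2\,\bar b'\cdot QD'b$. Thus $D'=D$.

Finally, by \eqref{poisson}, the Bloch transform of $G_\e(\phi)$ at $k=\e\xi$ is $(3\sqrt\e)^{-1}g_\e$, with $b=\tilde\phi(\xi)$. By \eqref{contraction}, $|g_\e|_\e\leq c(1+\xi^2)|b|$. The claims on the first and third functions follow from \eqref{fiberlimit}, \eqref{parseval} and dominated convergence. The second function coincides with the first.
\end{proof}

\section{Proof of the diffusive limit}\label{sec7}

We begin with a central limit theorem conditional on the schedule, which gives Theorem \ref{thm-quenched}. We then control the time increments and select the schedule of Theorem \ref{thm-det}.

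\subsection{Two chains with the same schedule}

As in \cite{BS}, we obtain the conditional limit from two copies of the system. We write $\mathbf E$ for the expectation over $(\eta^1,\eta^2,\omega)$ with law $\mu\otimes\mu\otimes\P$.

\begin{Lemma}\label{lem-quadratic}
Let $\Phi\in\mathcal W$ take values in $\mathcal E^\perp$, let $\alpha\in\R^2$, and set $\zeta_\e(s)=\sum_{l=1,2}\alpha_l(U^\omega_sZ_\e\Phi)(\eta^l)$ and $\sigma=|\alpha|^2\|\Phi\|^2_{L^2(\R;\H)}$. Then, for every $t>0$,
\[
\lim_{\e\to0}\mathbf E\,\Big|\int_0^t\big(\zeta_\e(s/\e^2)^2-\sigma\big)\,ds\Big|=0 .
\]
\end{Lemma}

\begin{proof}
The process $\zeta_\e$ is stationary. If we divide $[0,t/\e^2]$ into blocks of integer length $n$, we see that the upper limit is at most
\[
t\,\limsup_{\e\to0}\mathbf E\,\Big|\frac1n\sum_{m=0}^{n-1}\zeta_\e(m)^2-\sigma\Big| .
\]
Fix $\omega$. By Lemma \ref{lem-gauss}, the vector $(\zeta_\e(m))_{m<n}$ converges in law, with uniformly integrable squares, to a centered Gaussian vector with covariance $|\alpha|^2(\sU^\omega_m\Phi,\sU^\omega_{m'}\Phi)_{L^2(\R;\H)}$. We use dominated convergence in $\omega$, the Cauchy--Schwarz inequality and Wick's formula. They bound the square of the last upper limit by
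\[
\frac{2|\alpha|^4}{n^2}\sum_{m,m'<n}\E\,(\sU^\omega_m\Phi,\sU^\omega_{m'}\Phi)^2_{L^2(\R;\H)}\leq\frac{4|\alpha|^4}n\sum_{m<n}\E\,(\sU^\omega_m\Phi,\Phi)^2_{L^2(\R;\H)} .
\]
By \eqref{mixing}, this tends to zero as $n\to\infty$.
\end{proof}

For $\phi\in H^1$ we put
\[
v_t(\phi)=2\int_0^t\!\!\int_\R(\mathcal P_s\phi)'\cdot\Sigma(\mathcal P_s\phi)'\,dy\,ds=\int_\R\big(\phi\cdot Q\phi-\mathcal P_t\phi\cdot Q\mathcal P_t\phi\big)\,dy .
\]

\begin{Proposition}\label{prop-markov}
For every $t>0$ and $\phi\in H^1$, the quantity
\[
\delta_\e(t,\phi)=\sup_{|\Psi|\leq1}\E\,\Big|\int\Psi\,\Big(e^{iY^{\e,\omega}_t(\phi)}-e^{iY_\e(\mathcal P_t\phi)-v_t(\phi)/2}\Big)\,d\mu\Big|
\]
tends to zero as $\e\to0$. The supremum is over measurable functions $\Psi$ of $\eta$.
\end{Proposition}

\begin{proof}
By \eqref{static} we may assume that $\phi\in\mathcal S_0^2$. Let $\phi_s=\mathcal P_{t-s}\phi$ and $v=v_t(\phi)$. We apply \eqref{ito} to $s\mapsto G_\e(\phi_{\e^2s})$ on $[0,t/\e^2]$. The norm of the Lebesgue integral is at most $\int_0^t\|\e^{-2}LG_\e(\phi_s)-G_\e(D\phi_s'')\|\,ds$. By Proposition \ref{prop-corrected}, we get
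\begin{equation}\label{decomp}
Y^{\e,\omega}_t(\phi)=Y_\e(\mathcal P_t\phi)+M_\e+o(1),\qquad M_\e=\sum_a\int_0^{t/\e^2}U^\omega_{s-}\nabla_aG_\e(\phi_{\e^2s})\,\big(dN_a(s)-\gamma\,ds\big),
\end{equation}
where the error is small in $L^2(\mu)$, uniformly in $\omega$.

Let $M^l_\e=M_\e(\eta^l)$ and $\alpha\in\R^2$. Then $\alpha_1M^1_\e+\alpha_2M^2_\e$ is the terminal value of a square integrable martingale, in a filtration where $\eta^1$ and $\eta^2$ are known at time zero. Its predictable bracket is
\[
\gamma\sum_a\int_0^t\Big(\sum_l\alpha_l\big(U^\omega_{s/\e^2}\,\e^{-1}\nabla_aG_\e(\phi_s)\big)(\eta^l)\Big)^2ds .
\]
By Proposition \ref{prop-corrected}, we can replace $\e^{-1}\nabla_aG_\e(\phi_s)$ with $Z_\e(\phi_s'\cdot\chi_a)$. Since $Z_\e$ is isometric, we can then freeze $\phi_s$ on the intervals of a fine partition, with an error in $L^1$ that is small uniformly in $\e$. Lemma \ref{lem-quadratic} and \eqref{onsager} show that the bracket tends to $|\alpha|^2v$ in $L^1$. The same argument applies at intermediate times. The jumps are $\e$ times variables whose squares are uniformly integrable for each $s$, by Proposition \ref{prop-corrected} and Lemma \ref{lem-gauss}. By dominated convergence in $s$, the Lindeberg condition holds.

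The martingale central limit theorem (see \cite[Chapter VIII, Section 3]{JS}) states that under these two conditions the terminal value converges in law to a centered Gaussian of variance $|\alpha|^2v$. The martingale property and both conditions persist if we change the measure by uniformly bounded densities that depend only on $(\eta^1,\eta^2)$. Therefore, for any uniformly bounded functions $\Xi_\e(\eta^1,\eta^2)$,
\begin{equation}\label{stable}
\mathbf E\,\Big[\Xi_\e\,\Big(e^{i\alpha_1M^1_\e+i\alpha_2M^2_\e}-e^{-|\alpha|^2v/2}\Big)\Big]\to0 .
\end{equation}
If $|\Psi_\e|\leq1$, then
\[
\E\,\Big|\int\Psi_\e\big(e^{iM_\e}-e^{-v/2}\big)d\mu\Big|^2=\mathbf E\,\Big[\Psi_\e(\eta^1)\overline{\Psi_\e(\eta^2)}\big(e^{iM^1_\e}-e^{-v/2}\big)\big(e^{-iM^2_\e}-e^{-v/2}\big)\Big].
\]
This tends to zero, by \eqref{stable} with $\alpha=(1,-1)$, $(1,0)$ and $(0,-1)$. The functions $\Psi_\e$ are arbitrary, so they can absorb the factor $e^{iY_\e(\mathcal P_t\phi)}$. The claim then follows from \eqref{decomp}.
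\end{proof}

\subsection{Proof of Theorem \ref{thm-quenched}}

Let $\mathbf d$ be a datum with $n\geq2$, and let $t=t_n-t_{n-1}$. We obtain a shorter datum $\mathbf d'$ by deleting $(t_n,\phi_n)$ and adding $\mathcal P_t\phi_n$ to $\phi_{n-1}$. By \eqref{cov}, we have $F(\mathbf d)=e^{-v_t(\phi_n)/2}F(\mathbf d')$. We define
\[
\Delta^\omega_\e(\mathbf d)=\big|F^\omega_\e(\mathbf d)-e^{-v_t(\phi_n)/2}F^\omega_\e(\mathbf d')\big|,\qquad\delta_\e(\mathbf d)=\delta_\e(t,\phi_n).
\]
Fix the schedule up to time $t_{n-1}/\e^2$ in an arbitrary way. The evolution up to that time is invertible and preserves $\mu$. So $\exp(i\sum_{l<n}Y^{\e,\omega}_{t_l}(\phi_l))$ is a function $\Psi$ of the configuration at that time, and this configuration has law $\mu$. Consequently, if the schedule is prescribed on $[0,s]$, with $s\leq t_{n-1}/\e^2$, and is Poisson afterwards, then
\begin{equation}\label{defect}
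\E\,\Delta^\omega_\e(\mathbf d)\leq\delta_\e(\mathbf d).
\end{equation}
If $n=1$, then $F^\omega_\e(\mathbf d)=\int e^{iY_\e(\phi_1)}d\mu\to F(\mathbf d)$ for every $\omega$, by the classical central limit theorem. The general case follows by induction from \eqref{defect}, with $s=0$, and Proposition \ref{prop-markov}.\qed

\subsection{Time increments}

\begin{Lemma}\label{lem-osc}
For $\phi\in H^1$, $\e\in(0,1]$ and $\ell>0$ we have
\[
\E\sup_{s\leq\ell}\|U^\omega_sY_\e(\phi)-Y_\e(\phi)\|^4\leq c\,\e^4\ell^2\|\phi\|_{H^1}^4 .
\]
Moreover, for every schedule the curve $s\mapsto U^\omega_sY_\e(\phi)$ is Lipschitz in $L^2(\mu)$, with constant $c\,\e\|\phi\|_{H^1}$.
\end{Lemma}

\begin{proof}
The function $f=AY_\e(\phi)=\sqrt\e\sum_x(\phi(\e x+\e)-\phi(\e x))\cdot j_x$ is odd, and $\|f\|\leq c\,\e\|\phi\|_{H^1}$. Since $\nabla_aY_\e(\phi)=0$, the increment equals $\int_0^sU^\omega_{s'}f\,ds'$. This gives the Lipschitz bound and the case $\ell\leq1$.

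If $\ell>1$, let $u=(\ell^{-1}-L)^{-1}f$. By \eqref{energy}, $\|u\|\leq c\sqrt\ell\,\|f\|$ and $\|\nabla_au\|\leq c\|f\|$. By \eqref{ito},
\[
\int_0^sU^\omega_{s'}f\,ds'=\frac1\ell\int_0^sU^\omega_{s'}u\,ds'+u-U^\omega_su+M_s,
\]
where $M$ is an $L^2(\mu)$-valued martingale with quadratic variation at most $c\|f\|^2\sum_aN_a(\ell)$. The first three terms have norm at most $c\sqrt\ell\,\|f\|$. The Burkholder inequality in Hilbert spaces gives $\E\sup_{s\leq\ell}\|M_s\|^4\leq c\,\ell^2\|f\|^4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-det}}

{\em Step 1. Choice of the schedule.} Let $\e_m=2^{-m/2}$ and $I_m=(2^m,2^{m+1}]$, for $m\geq0$. Let $(\psi_q)_{q\geq1}$ be dense in the unit ball of $H^1$. Let $(\mathbf d_q)_{q\geq1}$ be dense, for each length, among the data whose last two times lie in $[1,2]$.

For $n\geq m$ and $l\geq0$, divide $I_m$ into $2^l$ equal intervals. Let $O_m(n,q,l)$ be the largest diameter, in $L^2(\mu)$, of the curve $s\mapsto U^\omega_sY_{\e_n}(\psi_q)$ over one of these intervals. By unitarity, it depends only on the schedule in $I_m$.

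We put no kicks in $[0,1]$. Suppose that the schedule has been chosen on $[0,2^m]$, and sample it on $I_m$ from the Poisson law. Lemma \ref{lem-osc} gives $\E\,O_m(n,q,l)^4\leq c\,2^{-2(n-m)-l}$. Together with \eqref{defect} and Doob's inequality, this shows that the nonnegative variables
\begin{gather*}
\sum_q2^{-q}\Delta^\omega_{\e_m}(\mathbf d_q),\qquad\sum_{n\geq m}\sum_{q,l}2^{-q+n-m+l/2}\,O_m(n,q,l)^4,\\
2^{-m}\sum_a\sup_{s\in I_m}\big|N_a(s)-N_a(2^m)-\gamma(s-2^m)\big|^2
\end{gather*}
have expectations at most $\sum_q2^{-q}\delta_{\e_m}(\mathbf d_q)$, $c$ and $c$, respectively. They depend only on the schedule up to time $2^{m+1}$. By Markov's inequality, there is a realization for which each of them is at most four times the corresponding bound. We choose it and proceed by induction on $m$.

The bound on the third variable gives $N_a(t)/t\to\gamma$. Since $\delta_\e\leq2$, the other two bounds and Proposition \ref{prop-markov} give
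\begin{equation}\label{selected}
\lim_{m\to\infty}\Delta^\omega_{\e_m}(\mathbf d_q)=0,\qquad O_m(n,q,l)\leq c_q\,2^{-(n-m)/4-l/8}.
\end{equation}

{\em Step 2. Equicontinuity.} Let $0\leq t'<t\leq2$ and $m\leq n$. The intersection of $[2^nt',2^nt]$ with $I_m$ is covered by at most two adjacent intervals of a generation $l$ such that $2^{-l}\leq2^{n-m+1}(t-t')$. By \eqref{selected}, it contributes at most $c_q2^{-(n-m)/8}(t-t')^{1/8}$ to the increment of the curve. By the Lipschitz bound, the intersection with $[0,1]$ contributes at most $c\,\e_n\min(1,2^n(t-t'))\leq c\,(t-t')^{1/2}$. Summing over $m$, we get
\[
\|Y^{\e_n,\omega}_t(\psi_q)-Y^{\e_n,\omega}_{t'}(\psi_q)\|\leq c_q\,(t-t')^{1/8}.
\]
By \eqref{static}, the maps $(t,\phi)\mapsto Y^{\e_n,\omega}_t(\phi)\in L^2(\mu)$, $n\geq0$, are thus equicontinuous at every point of $[0,2]\times H^1$. It follows from \eqref{selected} that $\Delta^\omega_{\e_n}(\mathbf d)\to0$ for every datum whose last two times lie in $[1,2]$.

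{\em Step 3. Scaling.} For $\theta>0$ let $\phi^\theta(y)=\sqrt\theta\,\phi(\theta y)$. Then
\[
Y^{\theta\e,\omega}_t(\phi)=Y^{\e,\omega}_{t/\theta^2}(\phi^\theta).
\]
Let $\mathbf d^\theta$ be the datum with entries $(t_l/\theta^2,\phi_l^\theta)$. We have
\begin{equation}\label{scaling}
F^\omega_{\theta\e}(\mathbf d)=F^\omega_\e(\mathbf d^\theta),\qquad\Delta^\omega_{\theta\e}(\mathbf d)=\Delta^\omega_\e(\mathbf d^\theta),\qquad F(\mathbf d^\theta)=F(\mathbf d).
\end{equation}
Take $\theta^2=2^m$, with $m\in\Z$. We find that the equicontinuity holds on $[0,\infty)\times H^1$, and that $\Delta^\omega_{\e_n}(\mathbf d)\to0$ whenever the last two times of $\mathbf d$ lie in one interval $[2^m,2^{m+1}]$.

Given a datum with $t_1>0$, we insert all the powers of two between its first and last times, with zero test functions. We can then remove the last time repeatedly, as in the proof of Theorem \ref{thm-quenched}, and we obtain $F^\omega_{\e_n}(\mathbf d)\to F(\mathbf d)$. The case $t_1=0$ follows by equicontinuity.

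Finally, every sequence $\e\to0$ has a subsequence of the form $\theta_l\e_{n_l}$, with $n_l\to\infty$ and $\theta_l\to\theta\in[2^{-1/2},1]$. By \eqref{scaling} and equicontinuity,
\[
F^\omega_{\theta_l\e_{n_l}}(\mathbf d)=F^\omega_{\e_{n_l}}(\mathbf d^{\theta_l})\to F(\mathbf d^\theta)=F(\mathbf d).
\]
This proves the convergence of the finite-dimensional distributions. The variable $Y^{\e,\omega}_t(\phi)$ has the law of $Y_\e(\phi)$, whose variance tends to that of $Y_t(\phi)$. Hence the squares are uniformly integrable, and the covariances converge too.\qed

\end{document}
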